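# Critical regularity and sharp moduli of continuity for solvable groups of finite rank acting on the interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a finitely generated, left-orderable, virtually solvable group $G$ of finite Hirsch length we attach an algebraic invariant $D\in\{0,1,2,\dots,\infty\}$. We prove that the critical regularity of $G$ on $[0,1]$ is $1+1/D$. Such a formula was known for nilpotent groups. For $1\le D<\infty$ we also find the exact threshold beyond the Hölder scale. If $\omega$ is a concave modulus and $\omega(t)^D/t$ is monotone near $0$, then $G$ acts faithfully by $C^{1,\omega}$ diffeomorphisms if and only if $\int_0^1\omega^{-D}<\infty$.

## 1. Introduction

The *critical regularity* $\operatorname{Crit}(G)$ is the supremum of the real numbers $r$ such that $G$ embeds in $\operatorname{Diff}^r_+([0,1])$. A countable group acts faithfully on $[0,1]$ by increasing homeomorphisms if and only if it is left-orderable. The action can then be made bi-Lipschitz [DKN], so $\operatorname{Crit}(G)\ge1$.

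A *modulus* is a concave increasing homeomorphism $\omega$ of $[0,1]$. We write $\operatorname{Diff}^{1,\omega}_+$ for the group of increasing $C^1$ diffeomorphisms $f$ of $[0,1]$ with $|f'(x)-f'(y)|\le C_f\,\omega(|x-y|)$. This group depends only on the germ of $\omega$ at $0$, up to a constant factor.

### Previous results

Let $G$ be finitely generated, torsion-free, nilpotent and non-abelian.

- Escayola and Rivas [ER], following [CJN, JNR], treated metabelian $G$. They embedded $G$ in $\operatorname{Diff}_+^{1+\alpha}([0,1])$ for each $\alpha<1/k$. Here $k=\operatorname{rank}(G/A)$, and $A$ is a maximal abelian subgroup containing $[G,G]$. They also proved $\operatorname{Crit}(\mathscr H_n)=1+1/n$ for the Heisenberg group of dimension $2n+1$.
- The best result so far is due to Escayola and Kleptsyn [EK]. For every such $G$, metabelian or not, they proved $\operatorname{Crit}(G)=1+1/d$, where $d$ is a minimax of growth degrees of Schreier graphs. Extending work of Navas [Na], they showed that the supremum is not attained. They also treated the circle and the half-open interval, which we do not consider.

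Outside the nilpotent case there are results for particular families, such as abelian-by-cyclic groups [BMNR] and Baumslag–Solitar groups [GR]. For general moduli, Kim and Koberda [KK] used the condition $\int\omega^{-d}<\infty$ to construct Denjoy-type actions on the circle. They proved a partial converse for $\mathbb Z^d$, under a hypothesis on the derivatives along the minimal set.

### New results

We say that $G$ has *finite rank* if it has a series $1=G_0\le\dots\le G_n=G$ of normal subgroups in which each factor is finite, or abelian of finite torsion-free rank. These are the virtually solvable groups of finite Hirsch length. They include all virtually nilpotent groups and all virtually polycyclic groups.

Let $G$ be finitely generated and of finite rank, with word length $|\cdot|$.

**Definition.** A *block* of $G$ is a pair $(K,\chi)$, where $K$ is a proper subgroup and $\chi:K\to\mathbb R$ is a homomorphism, such that:

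- **(B1)** $G/K$ has a $G$-invariant total order;
- **(B2)** $G/L$ is virtually nilpotent, where $L=\bigcap_g gKg^{-1}$;
- **(B3)** $|\chi(k)|$ is bounded by a polynomial in the length $|k|$ of $k$ in $G$.

The *kernel* of the block is $\bigcap_g g(\ker\chi)g^{-1}$. Its *degree* is the growth degree of the Schreier graph $G/K$, a positive integer computed in Lemma 4. Lemma 6 restates (B3) as a condition on eigenvalues.

For $d\ge0$, let $R_d$ be the intersection of the kernels of all homomorphisms $G\to\operatorname{Aff}_+(\mathbb R)$ and of all blocks of degree at most $d$. Put
$$D(G)=\min\{d\ge0: R_d=1\},\qquad \min\emptyset=\infty .$$

**Theorem 1.** *Let $G$ be a finitely generated left-orderable group of finite rank, and let $D=D(G)$.*

*(a) If $D=0$, then $G$ embeds in $\operatorname{Diff}^\infty_+([0,1])$.*

*(b) Suppose $1\le D<\infty$. Then $G$ embeds in $\operatorname{Diff}^{1,\omega}_+$ for every modulus $\omega$ with*
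$$\int_0^1\frac{dt}{\omega(t)^D}<\infty. \tag{1}$$
*Conversely, if $G$ embeds in $\operatorname{Diff}^{1,\omega}_+$ and $\omega(t)^D/t$ is monotone near $0$, then (1) holds.*

*(c) If $D=\infty$, then $G$ does not embed in $\operatorname{Diff}_+^{1+\alpha}([0,1])$ for any $\alpha>0$.*

*In particular, $\operatorname{Crit}(G)=1+1/D$, with $1/0=\infty$ and $1/\infty=0$.*

The monotonicity hypothesis is automatic when $D=1$. It also holds for all moduli that are products of powers of $t$ and of iterated logarithms of $1/t$. We do not claim the converse without it.

Theorem 1 goes beyond [ER] and [EK] in two ways. First, it computes the critical regularity for all groups in this class, including those of exponential growth. Second, it locates the threshold among moduli, which is new already for nilpotent groups. For example, if $\omega(t)=t^{1/n}\log^\beta(1/t)$ near $0$ with $\beta\geq0$, then $\mathscr H_n$ embeds in $\operatorname{Diff}^{1,\omega}_+$ exactly when $\beta>1/n$.

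The obstructions follow from a statement about arbitrary $C^1$ actions.

**Theorem 2.** *Let $G\le\operatorname{Diff}^1_+([0,1])$ be finitely generated and of finite rank, and let $d$ be an integer with $1\le d\le D(G)$. There are a finite set $T\subset G$, disjoint open intervals $I_v$, and $c>0$ such that the numbers $\varepsilon_v=\max_{f\in T}\operatorname{osc}_{I_v}f'$ satisfy*
$$\sum_{v:\ \varepsilon_v\ge\sigma}\varepsilon_v^{\,d}\ \ge\ c\log(1/\sigma)\qquad\text{for all small }\sigma>0. \tag{2}$$
*In particular, the derivative of some element of $G$ has infinite $d$-variation.*

**Sources of ideas.** Blocks generalize the stabilizer subgroups of [EK]. The construction follows the Pixton–Tsuboi strategy [Pi, Ts], as in [CJN, ER, EK]. For the obstruction we use Plante's quasi-invariant measures [Pl], and we compare displacements with a linear action, as in [BMNR]. In place of the random paths of [DKN, Na, EK], we use the isoperimetric argument of Coulhon and Saloff-Coste [CS] and Maz'ya's truncation method.

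## 2. Algebraic lemmas

Throughout, $G$ is finitely generated and of finite rank, with a finite symmetric generating set $S$. The letters $c,C$ denote positive constants that may change from line to line.

For a transitive $G$-set $X$ with base point $o$, put
$$|v|=\min\{|g|:go=v\},\qquad B(r)=\{v:|v|\le r\},\qquad \partial E=\{(v,s)\in E\times S: sv\notin E\}.$$

We use the following standard facts.

- **(F1)** A finitely generated nilpotent group with lower central series $\gamma_1\ge\gamma_2\ge\cdots$ has growth $\asymp r^{d_0}$, where $d_0=\sum_i i\operatorname{rank}(\gamma_i/\gamma_{i+1})$ [Ba, Gu]. For $a\in\gamma_i$ one has $|a^n|=O(n^{1/i})$ [Ba, Os].
- **(F2)** Subgroups of a finitely generated virtually nilpotent group are finitely generated and at most polynomially distorted [Os].
- **(F3)** A finitely generated virtually nilpotent group is finitely presented and has a polynomially bounded Dehn function [GHR]. By van Kampen's lemma, a trivial word is therefore freely equal to a product of polynomially many conjugates of relators and their inverses, with conjugators of polynomial length.
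- **(F4)** A finitely generated virtually solvable group is virtually nilpotent or has exponential growth [Mi, Wo].
- **(F5)** A virtually solvable subgroup of $GL_m(\mathbb C)$ has a triangularizable subgroup of finite index (Mal'cev; see [Ro, §15.1]).
- **(F6)** If a group is a union of finitely many subgroups, one of them has finite index [Ne].

A subgroup $H$ is *isolated* if $g^n\in H$ with $n\ne0$ implies $g\in H$. Stabilizers and kernels of order-preserving actions on totally ordered sets are isolated.

**Lemma 3.** *The intersection of any family of isolated subgroups of $G$ equals the intersection of a finite subfamily.*

*Proof.* Let $r_i(H)$ be the torsion-free rank of the image of $H\cap G_i$ in $G_i/G_{i-1}$, taken to be $0$ if that factor is finite. Suppose $H\le H'$ are isolated and $r_i(H)=r_i(H')$ for all $i$. We show by induction that $H'\cap G_i\le H$. If $x\in H'\cap G_i$, then a nonzero power of $x$ lies in $(H\cap G_i)(H'\cap G_{i-1})\subset H$, so $x\in H$. Thus $H=H'$.

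Now choose a finite intersection that minimizes $\sum_i r_i$. ∎

The growth formula in the next lemma is due to [EK] for nilpotent groups.

**Lemma 4.** *Let a finitely generated virtually nilpotent group $Q$ act transitively on an infinite set $X$. Let $Q_0$ be a nilpotent normal subgroup of finite index, with lower central series $Q_0=\gamma_1\ge\gamma_2\ge\cdots$. Put $H=\operatorname{Stab}_{Q_0}(o)$ and*
$$d=\sum_i i\operatorname{rank}\big(\gamma_i/(H\cap\gamma_i)\gamma_{i+1}\big).$$
*Then $|B(r)|\asymp r^d$, and $|\partial E|\ge c|E|^{1-1/d}$ for every finite nonempty $E\subset X$.*

*Proof.* Let $M_i(v)$ be the image of $\operatorname{Stab}_{Q_0}(v)\cap\gamma_i$ in $\gamma_i/\gamma_{i+1}$. Its rank does not depend on $v$, because the stabilizers are conjugate in $Q$. The subgroup $M_i(v)$ itself depends only on the $Q_0$-orbit of $v$, because $Q_0$ acts trivially on $\gamma_i/\gamma_{i+1}$.

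Given finitely many elements $e_{ij}\in\gamma_i$ and an integer $r\ge1$, consider the products
$$\prod_i\prod_j e_{ij}^{\,n_{ij}},\qquad 0\le n_{ij}<r^i,$$
taken in increasing order of $i$. By (F1) they have length at most $Cr$. Suppose the exponents of two such products $g,g'$ first differ at level $i$. Then $g^{-1}g'\in\gamma_i$, and its class modulo $\gamma_{i+1}$ is $\sum_j(n'_{ij}-n_{ij})\bar e_{ij}$.

Fix one of the finitely many $Q_0$-orbits $Y$. Choose the $\bar e_{ij}$ to be a maximal independent family modulo $M_i(v)$, for $v\in Y$. We obtain a set $P_r$ of $r^d$ elements of length at most $Cr$, such that $g\mapsto gv$ is injective on $P_r$ for every $v\in Y$. In particular $|B(Cr)|\ge r^d$.

Next choose instead $e_{ij}\in H\cap\gamma_i$, with $\bar e_{ij}$ a maximal independent family in $M_i(o)$. We obtain $r^{d_0-d}$ distinct elements of $H$ of length at most $Cr$. Multiplying them on the left by shortest representatives of the points of $B(r)$ gives $|B(r)|\,r^{d_0-d}$ distinct elements of $Q$ of length at most $(C+1)r$. By (F1), $|B(r)|\le Cr^d$. Since $X$ is infinite, $d\ge1$.

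Finally, given $E$, choose $Y$ with $|E\cap Y|\ge c|E|$, and let $r=\lceil(2|E|)^{1/d}\rceil$. For each $v\in E\cap Y$, at least half of the $g\in P_r$ satisfy $gv\notin E$. Hence some $g\in P_r$ has $|gE\setminus E|\ge c|E|/2$. On the other hand, $|gE\setminus E|\le|g|\,|\partial E|\le Cr|\partial E|$. ∎

Call a finite-dimensional real representation of $G$ *neutral* if every complex eigenvalue of every element has modulus one.

**Lemma 5.** *If $W$ is neutral and $0\ne\tau\in W$, then $c\le\|g\tau\|\le C(1+|g|)^{\dim W}$ for all $g\in G$.*

*Proof.* It suffices to prove this on a subgroup of finite index. By (F5) we may thus assume that $G$ acts on $W\otimes\mathbb C$ by upper triangular matrices, with diagonal entries of modulus one. The last nonzero coordinate of $\tau$ then keeps its modulus, which gives the lower bound.

Write each generator as a diagonal matrix plus a strictly upper triangular one, and expand a product of $n$ generators. Terms with at least $\dim W$ strictly triangular factors vanish. There are $O(n^{\dim W})$ other terms, and they are uniformly bounded. ∎

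If $N$ is normal in $G$, then $\operatorname{Hom}(N,\mathbb R)$ is finite-dimensional, because $G$ has finite rank. The group $G$ acts on it by $(g\xi)(a)=\xi(g^{-1}ag)$. We use a norm of the form
$$\|\xi\|=\max_{a\in F}|\xi(a)|,\qquad F\subset N\text{ finite}. \tag{3}$$

**Lemma 6.** *Let $K\le G$ satisfy (B2), let $\chi:K\to\mathbb R$ be a homomorphism, and put $\tau=\chi|_L$. Then (B3) holds if and only if the span $W$ of $G\tau$ in $\operatorname{Hom}(L,\mathbb R)$ is neutral.*

*Proof.* If (B3) holds, then for all $g,h\in G$ the norm $\|g^nh\tau\|$ grows at most polynomially in $|n|$. So $W$ is neutral.

Conversely, let $W$ be neutral. Choose a finite subset of $K$ that generates $K/L$. By (F2), each $k\in K$ can be written $k=k'l$, where $k'$ is a word in this subset of length polynomial in $|k|$, and $l\in L$. Both $|\chi(k')|$ and $|l|$ are polynomially bounded in $|k|$.

Take a finite presentation of $G/L$ on the generators $S$. Its relators represent finitely many elements of $L$. By (F3), $l$ is a product in $G$ of polynomially many elements $g a^{\pm1}g^{-1}$, where $a$ is one of these elements and $|g|$ is polynomially bounded. Finally $\chi(gag^{-1})=(g^{-1}\tau)(a)$, which is polynomially bounded by Lemma 5. ∎

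## 3. Construction of actions

**Proposition 7.** *Let $(K,\chi)$ be a block of degree at most $d$, and let $\omega$ be a modulus with $\int_0^1\omega^{-d}<\infty$. There is a homomorphism $G\to\operatorname{Diff}^{1,\omega}_+$ whose kernel is the kernel of the block, and for which all derivatives at $0$ and $1$ equal $1$.*

*Proof.* Let $X=G/K$ with base point $o=K$, and put $\langle v\rangle=1+|v|$. Choose $g_v\in G$ with $g_vo=v$ and $|g_v|=|v|$. Define
$$\beta(g,v)=\chi(g_{gv}^{-1}\,g\,g_v).$$
Then $\beta(gh,v)=\beta(g,hv)+\beta(h,v)$. By (B3), there is an integer $q\ge1$ such that
$$|\beta(s,v)|\le C\langle v\rangle^{q-1}\qquad(s\in S,\ v\in X). \tag{4}$$

*Lengths.* For $0<w\le1$, the bound $|B(r)|\le Cr^d$ and a dyadic decomposition give $\sum_v(1+w\langle v\rangle)^{-d-1}\le Cw^{-d}$. We can therefore choose $c_0>0$ so that the numbers
$$\ell_v=c_0\int_0^1\frac{dt}{(1+\langle v\rangle\,\omega(t))^{d+1}}$$
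have sum $1$. They satisfy
$$\Big|\log\frac{\ell_{sv}}{\ell_v}\Big|\le\frac C{\langle v\rangle},\qquad \ell_v\le\frac C{\langle v\rangle},\qquad \omega(\ell_v)\ge\frac c{\langle v\rangle}. \tag{5}$$
The first bound follows from $1\le\frac{1+(r+1)w}{1+rw}\le1+\frac1r$. The second follows from $(1+x)^{-d-1}\le x^{-d}$. For the third, integrating over $[0,\omega^{-1}(1/\langle v\rangle)]$ gives $\ell_v\ge c\,\omega^{-1}(1/\langle v\rangle)$, and we then use concavity of $\omega$.

Using the order (B1), put $x_v=\sum_{w<v}\ell_w$ and $I_v=(x_v,x_v+\ell_v)$. These intervals are disjoint, and their union has full measure in $[0,1]$.

*Charts.* Fix an increasing smooth diffeomorphism $h:\mathbb R\to(0,1)$ with $h(x)=|x|^{-1/q}$ near $-\infty$ and $h(x)=1-x^{-1/q}$ near $+\infty$. For $\lambda>0$ and $b\in\mathbb R$, set $\psi_{\lambda,b}(y)=h(\lambda h^{-1}(y)+b)$. For small $y>0$,
$$\psi_{\lambda,b}(y)=y(\lambda-by^q)^{-1/q},\qquad 1-\psi_{\lambda,b}(1-y)=y(\lambda+by^q)^{-1/q}.$$
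So $\psi_{\lambda,b}(y)$ is jointly smooth in $(\lambda,b,y)$, up to and including $y=0,1$. Its derivative at both endpoints is $\lambda^{-1/q}$. Since $\psi_{1,0}=\mathrm{id}$, for parameters in any fixed compact set we have
$$\|\psi_{\lambda,b}''\|_\infty\le C(|\lambda-1|+|b|). \tag{6}$$

*The action.* Define $h_v:\mathbb R\to I_v$ by $h_v(x)=x_v+\ell_v\,h(\ell_v^qx)$. Let $G$ act on $\bigcup_vI_v$ by
$$g\,h_v(x)=h_{gv}\big(x+\beta(g,v)\big).$$
This is an action by the cocycle identity. An element $g$ acts trivially exactly when $g_v^{-1}gg_v\in\ker\chi$ for all $v$, that is, when it lies in the kernel of the block.

A generator $s$ acts on $I_v$ by
$$x_v+\ell_vy\ \mapsto\ x_{sv}+\ell_{sv}\psi_{\lambda,b}(y),\qquad \lambda=(\ell_{sv}/\ell_v)^q,\quad b=\ell_{sv}^{\,q}\,\beta(s,v).$$
Its derivative at the endpoints of $I_v$ is $(\ell_{sv}/\ell_v)\lambda^{-1/q}=1$. By (4) and (5), $|\log\lambda|+|b|\le C/\langle v\rangle$. For $x,y\in\overline{I_v}$, estimates (5) and (6) and concavity give
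$$|s'(x)-s'(y)|\le\frac{C|x-y|}{\langle v\rangle\,\ell_v}\le C|x-y|\,\frac{\omega(\ell_v)}{\ell_v}\le C\omega(|x-y|).$$

Extend the function $s'$ by $1$ outside $\bigcup_v I_v$. The last estimate then holds on all of $[0,1]$ with $2C$ in place of $C$, as one sees by passing through the endpoints of the intervals containing $x$ and $y$. The primitive $x\mapsto\int_0^xs'$ lies in $\operatorname{Diff}^{1,\omega}_+$. It sends $x_v$ to $\sum_{w<v}\ell_{sw}=x_{sv}$, so it extends $s$. The relations of $G$ hold on a dense set, hence everywhere. ∎

**Proof of Theorem 1(a) and of the first assertion of 1(b).** We recall the Muller–Tsuboi flattening of the affine group. Conjugate $\operatorname{Aff}_+(\mathbb R)$ by a smooth diffeomorphism $\mathbb R\to(0,1)$ equal to $1/\log\log|x|$ near $-\infty$ and to $1-1/\log\log x$ near $+\infty$. In terms of the distance $y$ to an endpoint, the map $x\mapsto\lambda x+b$ becomes $y\mapsto\tilde y$, where
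$$\frac1{\tilde y}=\frac1y+\log\Big(1+e^{-1/y}\log\big(\lambda\pm b\,e^{-e^{1/y}}\big)\Big).$$
The last term is smooth and flat at $y=0$. So $\operatorname{Aff}_+(\mathbb R)$ acts faithfully on $[0,1]$ by smooth diffeomorphisms that are infinitely tangent to the identity at both endpoints.

Now let $D<\infty$. By Lemma 3, there are finitely many affine representations and blocks of degree at most $D$ whose kernels intersect trivially. Place the corresponding actions on adjacent intervals, using Proposition 7 for the blocks. If $D=0$, only affine representations occur, and the resulting faithful action is smooth. If $D\ge1$ and (1) holds, it is $C^{1,\omega}$, because $\omega(t)\ge t$ and all derivatives at the junctions equal $1$. ∎

## 4. A function attached to a $C^1$ action

### Translation numbers and displacements

Let $\nu$ be a nonzero Radon measure on an open interval $J$. Write $\int_x^y$ for $\int_{[x,y)}$ if $x\le y$, and for $-\int_{[y,x)}$ otherwise. If an increasing homeomorphism $a$ of $J$ preserves $\nu$, its *translation number*
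$$\tau_\nu(a)=\int_x^{ax}d\nu$$
does not depend on $x$. The map $\tau_\nu$ is a homomorphism. If $a$ has a fixed point, then $\tau_\nu(a)=0$. Otherwise the iterates of a fundamental domain of $a$ cover $J$, so $\tau_\nu(a)$ is nonzero and has the sign of $ax-x$.

The next lemma says that displacement is nearly proportional to translation number. It is essential below that the error is linear in $\varepsilon$.

**Lemma 8.** *Let $a,b$ be increasing $C^1$ diffeomorphisms of $J$ that preserve $\nu$, with $|a'-1|\le\varepsilon$ and $|b'-1|\le\varepsilon$. Suppose that their translation numbers are nonzero, that $M^{-1}\le|\tau_\nu(a)/\tau_\nu(b)|\le M$, and that $M\varepsilon\le1/2$. Then for each $x\in J$, the positive numbers*
$$p=\frac{ax-x}{\tau_\nu(a)},\qquad q=\frac{bx-x}{\tau_\nu(b)}$$
*satisfy $|\log(p/q)|\le3M\varepsilon$.*

*Proof.* Put $P(y)=\int_x^y t\,d\nu(t)$. By invariance of $\nu$,
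$$\int_x^{ax}(bt-t)\,d\nu(t)=P(bax)-P(bx)-P(ax).$$
Since $\tau_\nu(ab)=\tau_\nu(ba)$, the half-open interval between $abx$ and $bax$ has measure zero. So $P(abx)=P(bax)$, and therefore
$$\int_x^{ax}(bt-t)\,d\nu(t)=\int_x^{bx}(at-t)\,d\nu(t).$$
The left side differs from $\tau_\nu(a)(bx-x)$ by at most $\varepsilon\,|\tau_\nu(a)|\,|ax-x|$. The symmetric estimate holds for the right side. Dividing by $|\tau_\nu(a)\tau_\nu(b)|$ gives $|p-q|\le M\varepsilon(p+q)$, which implies the claim. ∎

### The setting

For the rest of this section, $G\le\operatorname{Diff}^1_+([0,1])$, and $A$ is a nontrivial abelian normal subgroup of $G$. Let $I$ be a component of the complement of the common fixed set of $A$. Put
$$K=\operatorname{Stab}_G(I),\qquad X=G/K,\qquad I_{gK}=gI .$$
Since $A$ is normal, the intervals $I_v$, $v\in X$, are pairwise disjoint. Their positions give a $G$-invariant total order on $X$. In particular, $X$ is infinite if $K\ne G$.

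**Lemma 9.** *There are an element $a_0\in A$, an $A$-invariant Radon measure $\mu$ on $I$, and a homomorphism $\lambda:K\to\mathbb R_{>0}$, such that $\tau_\mu(a_0)=1$ and $k_*\mu=\lambda(k)\mu$ for all $k\in K$.*

*Proof.* Choose a finitely generated subgroup of $A$ with torsion quotient. An increasing homeomorphism has the same fixed points as its nonzero powers, so the generators of this subgroup have no common fixed point in $I$.

Finitely many commuting increasing homeomorphisms of $I$, each with a fixed point, have a common one. Indeed, suppose $x$ is fixed by the first $j$ maps, and the next map $f$ fixes $y$. Then one of the sequences $f^{\pm n}x$ converges to a point between $x$ and $y$, and this point is fixed by all $j+1$ maps. Hence some $a_0\in A$ satisfies $a_0x>x$ throughout $I$.

Let $\mathcal M$ be the set of $A$-invariant Radon measures $\nu$ on $I$ with $\tau_\nu(a_0)=1$. We identify it with the set of $A$-invariant probability measures on the circle $I/\langle a_0\rangle$. It is compact and convex, and it is nonempty because $A$ is abelian.

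The homomorphism $\tau_\nu|_A$ is the same for all $\nu\in\mathcal M$. Indeed, $\tau_\nu(a)$ is determined by the signs of the numbers $\tau_\nu(a^ma_0^{-n})$, and these signs do not depend on $\nu$. So $\lambda(k)=\tau_\nu(k^{-1}a_0k)>0$ does not depend on $\nu$, and $\nu\mapsto k_*\nu/\lambda(k)$ is a continuous affine action of $K$ on $\mathcal M$. As $K$ is amenable, this action has a fixed point $\mu$. The identity $k_*\mu=\lambda(k)\mu$ shows that $\lambda$ is a homomorphism. ∎

**Proposition 10.** *Suppose $K\neq G$. Let $N$ be a normal subgroup of $G$ with $A\le N\le K$ that preserves $\mu$, and put $\tau=\tau_\mu|_N$. Then:*

*(a) The span $W$ of $G\tau$ in $\operatorname{Hom}(N,\mathbb R)$ is neutral.*

*(b) The group $K$ preserves $\mu$.*

*(c) There are a finite set $T\subset G$ and a function $u:X\to\mathbb R$ with the following property. The numbers $\varepsilon_v=\max_{f\in T}\operatorname{osc}_{I_v}f'$ tend to $0$ as $|v|\to\infty$, and*
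$$e^{-u(v)}\le C\varepsilon_v,\qquad |u(sv)-u(v)|\le C\max(\varepsilon_v,\varepsilon_{sv})\qquad(v\in X,\ s\in S). \tag{7}$$

*Proof.* Take $F\subset N$ as in (3), and let
$$T=S\cup F\cup\{sas^{-1}:s\in S,\ a\in F\}.$$
Since $\sum_v|I_v|\le1$ and the derivatives are uniformly continuous, $\varepsilon_v\to0$. Each $a\in T\cap N$ preserves every $I_v$, so it has derivative $1$ somewhere in $I_v$. Thus $|a'-1|\le\varepsilon_v$ on $I_v$.

*Step 1: a scale function.* Let $v=gK$. The translation number of $N$ on $I_v$ for the measure $g_*\mu$ is $g\tau$. For $k\in K$ we have $k\tau=\lambda(k)\tau$, so the ray through $g\tau$ depends only on $v$. We may therefore choose $b_v\in F$, depending only on $v$, with $|(g\tau)(b_v)|=\|g\tau\|$. Define
$$\delta_v=\frac{\sup_{I_v}|b_vx-x|}{|I_v|},\qquad \kappa(g)=\frac{\delta_v}{\|g\tau\|}.$$
Then $0<\delta_v\le\min(1,\varepsilon_v)$. We claim that
$$|\log\kappa(sg)-\log\kappa(g)|\le C\max(\varepsilon_v,\varepsilon_{sv})\qquad(s\in S,\ g\in G,\ v=gK). \tag{8}$$

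Put $w=sv$, $a=sb_vs^{-1}$ and $\xi=sg\tau$. Then $|\xi(a)|=\|g\tau\|$ and $|\xi(b_w)|=\|sg\tau\|$. The ratio of these two numbers lies in $[M^{-1},M]$, where $M$ is the largest operator norm of an element of $S$.

By the mean value theorem, for $x\in I_v$ there are $y,z\in I_v$ with
$$\frac{|a(sx)-sx|}{|I_w|}=\frac{s'(y)}{s'(z)}\cdot\frac{|b_vx-x|}{|I_v|}.$$
So the number
$$\kappa^*=\frac{\sup_{I_w}|ax-x|}{|\xi(a)|\,|I_w|}$$
satisfies $|\log\kappa^*-\log\kappa(g)|\le C\varepsilon_v$. If $M\varepsilon_w\le1/2$, Lemma 8 applied to $a$ and $b_w$ on $I_w$ gives $|\log\kappa^*-\log\kappa(sg)|\le3M\varepsilon_w$. This proves (8) in that case.

Only finitely many pairs $(v,s)$ have $M\varepsilon_{sv}>1/2$, and the left side of (8) depends only on $(v,s)$. Enlarging $C$ proves (8) in general.

*Step 2: neutrality.* Let $h_1\tau,\dots,h_m\tau$ be a basis of $W$. Suppose that $g\in G$ fixes none of the points $h_iK$. Since $X$ is ordered, for each $i$ the points $g^nh_iK$, $n\in\mathbb Z$, are distinct. They therefore leave every ball of $X$ as $|n|\to\infty$. Applying (8) along a fixed word for $g$ gives
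$$\log\kappa(g^{n+1}h_i)-\log\kappa(g^nh_i)\to0\qquad(|n|\to\infty).$$
Consequently $\|g^nh_i\tau\|\le1/\kappa(g^nh_i)=e^{o(|n|)}$ for each $i$. So all eigenvalues of $g$ on $W$ have modulus one.

By (F5), some finite-index subgroup $\Gamma\le G$ acts triangularly on $W\otimes\mathbb C$. Let $\Gamma_1$ be the kernel of the homomorphism $\Gamma\to\mathbb R^m$ that records the logarithms of the moduli of the diagonal entries. We have just shown that
$$\Gamma=\Gamma_1\cup\bigcup_{i=1}^m(\Gamma\cap h_iKh_i^{-1}).$$
The last $m$ subgroups have infinite index in $\Gamma$, because $X$ is infinite. By (F6), $\Gamma_1$ has finite index. So every element of $G$ has a nonzero power in $\Gamma_1$, which proves (a).

*Step 3.* For $k\in K$, the number $\lambda(k)$ is a positive eigenvalue of $k$ on $W$. Hence $\lambda(k)=1$, which is (b). It follows that $\kappa(g)$ depends only on $gK$. Put $u(gK)=-\log\kappa(g)$. The first inequality in (7) follows from $\delta_v\le\varepsilon_v$ and the lower bound in Lemma 5. The second is (8). ∎

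## 5. A discrete inequality

**Proposition 11.** *Let $X$ be an infinite transitive $G$-set and let $d\ge1$. Let $u:X\to\mathbb R$ and $\varepsilon:X\to(0,\infty)$ satisfy (7), with $\varepsilon_v\to0$ as $|v|\to\infty$. Assume one of the following:*

*(i) there is $c_0>0$ with $|\partial E|\ge c_0|E|^{1-1/d}$ for all finite nonempty $E\subset X$;*

*(ii) there is $\eta>0$ with $|B(r)|\ge e^{\eta r}$ for all large $r$.*

*Then (2) holds.*

*Proof.* Write $\Sigma(\sigma)$ for the left side of (2). It is nonincreasing in $\sigma$. So it suffices to find $c_1,c_2>0$ such that
$$\Sigma(c_1e^{-2m})\ge c_2m\qquad\text{for all large integers }m. \tag{9}$$
Let $E_m=\{u\le m\}$ and $n_m=|E_m|$. On $E_m$ we have $\varepsilon_v\ge e^{-m}/C$, so $n_m$ is finite.

*Case 1: $n_m\ge e^{(d+1)m}$.* Then $\Sigma(e^{-m}/C)\ge C^{-d}e^m$, which gives (9) for this $m$.

Under (ii), this case occurs for all large $m$. Indeed, summing (7) along geodesics from $o$ gives
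$$\max_{B(r)}u\le u(o)+2C\sum_{j=0}^r\max_{|v|=j}\varepsilon_v ,$$
and the right side divided by $r$ tends to $0$. So $E_m$ contains $B(\lceil(d+1)m/\eta\rceil)$ for all large $m$.

*Case 2: (i) holds and $n_m<e^{(d+1)m}$.* Fix an integer $k_0\ge u(o)$, and let $M=e^{4(d+1)}$. Call an integer $k\in[k_0,m)$ *good* if $n_{k+1}\le Mn_k$. Since $n_{k_0}\ge1$, at most $m/4$ of these integers are not good. So for large $m$, at least $m/2$ are good.

For good $k$, put
$$u_k=\min\big(1,\max(0,k+1-u)\big),\qquad \Delta_k(v,s)=\max\big(0,\,u_k(v)-u_k(sv)\big).$$
For $0<t<1$ we have $E_k\subset\{u_k>t\}\subset E_{k+1}$. By (i),
$$\sum_{(v,s)}\Delta_k(v,s)=\int_0^1|\partial\{u_k>t\}|\,dt\ge c_0n_k^{1-1/d}.$$
At most $|S|Mn_k$ terms of this sum are nonzero. Hence the terms smaller than
$$\theta_k=\frac{c_0}{2|S|M}\,n_k^{-1/d}$$
contribute at most $\frac12c_0n_k^{1-1/d}$. It follows that
$$\sum_{(v,s):\ \Delta_k(v,s)\ge\theta_k}\Delta_k(v,s)^d\ \ge\ \theta_k^{\,d-1}\cdot\tfrac12c_0n_k^{1-1/d}=c_3,$$
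where $c_3>0$ is independent of $k$ and $m$. Also $\theta_k\ge c_4e^{-2m}$, because $n_k\le n_m<e^{2dm}$.

Put $\Delta(v,s)=|u(v)-u(sv)|$. We have $\sum_k\Delta_k\le\Delta$, and hence $\sum_k\Delta_k^d\le\Delta^d$. Summing over good $k$ gives
$$\sum_{(v,s):\ \Delta(v,s)\ge c_4e^{-2m}}\Delta(v,s)^d\ \ge\ c_3m/2 .$$
Assign each pair $(v,s)$ to whichever of $v$ and $sv$ has the larger value of $\varepsilon$, breaking ties arbitrarily. Each vertex receives at most $2|S|$ pairs. The second inequality in (7) now gives (9). ∎

## 6. The obstructions

**Proof of Theorem 2.** Since $d\le D(G)$, the normal subgroup $R_{d-1}$ is nontrivial. Let $i$ be the least index with $A:=R_{d-1}\cap G_i\ne1$. Then $A$ is normal in $G$, is torsion-free, and embeds in $G_i/G_{i-1}$. So it is abelian. Take $I,K,X,a_0,\mu,\lambda$ as in Section 4, and fix $x_0\in I$. The formula
$$\rho(k)(t)=\lambda(k)^{-1}t+\int_{x_0}^{kx_0}d\mu$$
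defines a homomorphism $K\to\operatorname{Aff}_+(\mathbb R)$ with $\rho(a_0)(t)=t+1$. Since $a_0\in R_{d-1}$, we conclude that $K\ne G$.

Apply Proposition 10 with $N=A$. We obtain $T$ and $u$ satisfying (7). We also learn that $K$ preserves $\mu$, so $\chi=\tau_\mu$ is a homomorphism on $K$ with $\chi(a_0)=1$. Let $L\ge A$ be the kernel of the action on $X$. It remains to verify (i) or (ii) of Proposition 11.

Suppose first that $G/L$ is not virtually nilpotent. By (F4), it has exponential growth. By Lemma 3, $L$ is the intersection of the stabilizers of finitely many points $v_1,\dots,v_j\in X$, which lie in some ball $B(r_0)$. The map $gL\mapsto(gv_1,\dots,gv_j)$ embeds the ball of radius $r$ in $G/L$ into $B(r+r_0)^j$. So (ii) holds.

Suppose now that $G/L$ is virtually nilpotent. Proposition 10(a) with $N=L$, together with Lemma 6, shows that $\chi$ satisfies (B3). Thus $(K,\chi)$ is a block. Its kernel does not contain $a_0\in R_{d-1}$, so its degree is at least $d$. Lemma 4 gives (i). ∎

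**Lemma 12.** *Let $I_v$ be disjoint subintervals of $[0,1]$, and let $\varepsilon_v\le C\omega(|I_v|)$ be positive numbers satisfying (2). If $\omega(t)^d/t$ is monotone near $0$, then $\int_0^1\omega^{-d}<\infty$.*

*Proof.* If $\omega(t)^d/t$ were nondecreasing near $0$, it would be bounded. Then $\sum\varepsilon_v^d\le C\sum|I_v|<\infty$, contrary to (2). So it is nonincreasing near $0$. Equivalently, $\varphi(s)=\omega^{-1}(s)/s^d$ is nondecreasing on some interval $(0,s_0]$.

Enlarge $C$ so that the numbers $\eta_v=\varepsilon_v/C$ are all at most $s_0$. Then $|I_v|\ge\eta_v^d\,\varphi(\eta_v)$. Put
$$\varphi_j=\varphi(2^{-j}),\qquad \Sigma_j=\sum_{\eta_v\ge2^{-j}}\eta_v^d .$$
By (2), there is $j_0$ with $2^{-j_0}\le s_0$ and $\Sigma_j\ge cj$ for all $j\ge j_0$. For $J>j_0$, summation by parts gives
$$
\begin{aligned}
1\ge\sum_v|I_v|&\ge\Sigma_{j_0}\varphi_{j_0}+\sum_{j=j_0+1}^J(\Sigma_j-\Sigma_{j-1})\varphi_j\\
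&=\sum_{j=j_0}^{J-1}\Sigma_j(\varphi_j-\varphi_{j+1})+\Sigma_J\varphi_J\ \ge\ c\sum_{j=j_0+1}^J\varphi_j .
\end{aligned}
$$
So $\sum_j\varphi_j<\infty$. The set $\{2^{-j-1}<\omega\le2^{-j}\}$ has length at most $\omega^{-1}(2^{-j})$, so it contributes at most $2^d\varphi_j$ to $\int\omega^{-d}$. ∎

**End of the proof of Theorem 1.** The converse in (b) follows from Theorem 2 and Lemma 12 with $d=D$.

For (c), suppose that $G\le\operatorname{Diff}_+^{1+\alpha}([0,1])$ with $0<\alpha<1$. Apply Theorem 2 with an integer $d\ge1/\alpha$. Then $\sum\varepsilon_v^d\le C\sum|I_v|<\infty$, which contradicts (2).

The formula for $\operatorname{Crit}(G)$ follows by taking $\omega(t)=t^\alpha$ with $0<\alpha\le1$, and by using $\operatorname{Crit}(G)\ge1$ when $D=\infty$. ∎

The same argument determines the moduli for which Kopell's lemma holds, with no monotonicity hypothesis.

**Corollary 13.** *Let $\omega$ be any modulus. The following are equivalent:*

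- *there are commuting $f,g\in\operatorname{Diff}_+^{1,\omega}$ such that $f$ has no fixed point in $(0,1)$, while $g\ne\mathrm{id}$ has one;*
- *$\int_0^1dt/\omega(t)<\infty$.*

*Proof.* If the integral converges, apply Proposition 7 to $G=\mathbb Z^2$, $K=\mathbb Z\times0$ and $\chi(n,0)=n$. Take $f$ and $g$ to be the images of $(0,1)$ and $(1,0)$.

Conversely, apply Section 4 to $G=\langle f,g\rangle$ and $A=\langle g\rangle$. The interval $I$ has an endpoint in $(0,1)$, so $f\notin K$. Every infinite transitive $G$-set satisfies (i) with $d=1$. Propositions 10 and 11 give (2) with $d=1$. Lemma 12 applies because $\omega(t)/t$ is nonincreasing. ∎

## 7. Examples

**Nilpotent groups.** For virtually nilpotent $G$, conditions (B2) and (B3) are automatic, the latter by (F2). For torsion-free non-abelian nilpotent $G$, Theorem 1 shows that $D(G)$ equals the integer found in [EK].

In the setting of [ER], we have $G/A\cong\mathbb Z^k$. The blocks $(A,\chi)$ have degree $k$, and their kernels intersect trivially. So $D(G)\le k$. Hence $G$ embeds in $\operatorname{Diff}^{1,\omega}_+$ for $\omega(t)=t^{1/k}\log^\beta(1/t)$ whenever $\beta>1/k$. This single action is $C^{1+\alpha}$ for every $\alpha<1/k$. Since $\operatorname{Crit}(\mathscr H_n)=1+1/n$ by [ER], we have $D(\mathscr H_n)=n$. This gives the threshold stated in the introduction.

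**Groups of exponential growth.** Let $z_1,\dots,z_k$, with $k\geq 1$, be multiplicatively independent algebraic numbers of modulus one. Assume that no real embedding of $\mathbb Q(z_1,\dots,z_k)$ makes all the $z_j$ positive. Put
$$A=\mathbb Z[z_1^{\pm1},\dots,z_k^{\pm1}],\qquad G=A\rtimes\langle z_1,\dots,z_k\rangle .$$
This is a finitely generated, left-orderable group of finite rank, consisting of isometries of $\mathbb C$. We claim that $D(G)=k$.

A word of length $n$ moves $0\in\mathbb C$ by $O(n)$. So $(A,\operatorname{Re})$ and $(A,\operatorname{Im})$ are blocks of degree $k$, and $D(G)\le k$. For the reverse inequality we show that $A\le R_{k-1}$. We use the fact that every nonzero ideal of $A$ contains a nonzero integer.

An affine representation sends $(z_1-1)A\subset[G,G]$ to translations, and hence sends $A$ to translations. The translation lengths satisfy $\tau(z_ja)=\lambda_j\tau(a)$ with $\lambda_j>0$. If $\tau\ne0$, then $z_j\mapsto\lambda_j$ defines a real embedding of the field, which is excluded. So every affine representation kills $A$.

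Now let $(K,\chi)$ be a block. By (B2), $K$ contains the iterated commutators $p(z_1^p-1)^qA$ for some $p,q\ge1$. Since $K$ is isolated, $A\le K$. If $K=A$, the degree is $k$. Otherwise $\chi$ vanishes on $(z-1)A$ for some $z\ne1$, hence on $A$, and $A$ lies in the kernel of the block. This proves the claim.

The same commutators show that $G$ is not virtually nilpotent, so it has exponential growth. One may take $z_j=\pi_j/\bar\pi_j$, where the $\pi_j$ are Gaussian primes over distinct rational primes congruent to $1$ modulo $4$. Thus every value $1+1/k$ is the critical regularity of a metabelian group of exponential growth.

For a polycyclic example, let $k=1$ and let $z_1$ be a non-real root of $x^4+x^3-x^2+x+1$. This root has modulus one, and its two real conjugates are negative and different from $-1$. The resulting group $\mathbb Z^4\rtimes\mathbb Z$ embeds in $\operatorname{Diff}^{1,\omega}_+$ if and only if $\int_0^1dt/\omega(t)<\infty$.
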